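\documentclass[envcountsame]{llncs}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\PP}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calN}{\mathcal N}
\newcommand{\sep}{\mathrm{sep}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Encoding algebraic geometry codes in quasi-linear time over fields of non-square order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
Over every finite field whose order is neither a prime nor a square, we construct linear codes which attain the bound of Bassa, Beelen, Garcia and Stichtenoth and have a systematic encoder running in quasi-linear time. The encoder is deterministic, needs no precomputation, and is available throughout the range of rates. When the field has more than $125$ elements, this gives codes above the Gilbert--Varshamov bound. The method is to reduce poles with a high power of the Cartier operator in a tower of Artin--Schreier extensions.
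\end{abstract}

Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ} showed that curves with many rational points give codes over $\F_q$ which are better than random ones. A sequence of curves of growing genus $g$ with at least $(\lambda-o(1))g$ rational points yields codes whose rate and relative distance sum to at least $1-1/\lambda$ in the limit. For square $q$ one can take $\lambda=\sqrt q-1$. For $q=p^n$ with $p$ prime and $n\geq 3$ odd, Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} obtained the value $\lambda$ given by
\begin{equation}\label{lambda}
\frac{2}{\lambda}=\frac{1}{p^{(n-1)/2}-1}+\frac{1}{p^{(n+1)/2}-1},
\end{equation}
and deduced that the Gilbert--Varshamov bound is exceeded for all such $q>125$ \cite{BBGSgv}.

Encoding these codes quickly has been a persistent difficulty. Multiplication by a generator matrix takes time quadratic in the length $N$, and the matrix must first be found. The linear-time encodable codes of Spielman \cite{Spielman} and of Druk and Ishai \cite{DI} are not known to exceed the Gilbert--Varshamov bound. Quasi-linear encoders exist for certain plane curves \cite{BRS}, but over a fixed field these curves have boundedly many points. For square $q\geq 19^2$, Narayanan and Weidner \cite{NW} found codes above the Gilbert--Varshamov bound which can be encoded, after precomputation, in time $O(N^{1.19})$, at the price of a larger loss than $1/\lambda$. Their method is tied to the Garcia--Stichtenoth tower, which requires $q$ to be a square. For non-square $q$, we know of no earlier subquadratic encoder for codes with the parameters given by (\ref{lambda}).

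In this article we reach quasi-linear time with no asymptotic loss in the parameters. We count operations in $\F_q$ and on indices of $O(\log N)$ bits.

\begin{theorem}\label{main}
Let $q=p^n$ with $n\geq 3$ odd, let $\lambda$ be as in \textup{(\ref{lambda})}, and let $R$ be a rational number with $0<R<1-1/\lambda$. There are an integer $N_0\geq1$ and, for all large $r$, linear codes over $\F_q$ of length $N=N_0p^r$, dimension $K$ and minimum distance $d$, such that
\[ \lim_{r\to\infty}\frac KN=R \qquad\text{and}\qquad \liminf_{r\to\infty}\frac dN\geq 1-R-\frac1\lambda. \]
Moreover, there is a deterministic algorithm which, given $r$ and a message in $\F_q^K$, computes its systematic encoding in
\[ N(\log N)^4(\log\log N)^{O(1)} \]
operations.
\end{theorem}

Here \emph{systematic} means that the message appears in a fixed set of $K$ coordinates of the codeword. Thus one can also test whether a word is a codeword within the same time. The cost of constructing the code is included in the bound.

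\begin{corollary}\label{GV}
Let $q>125$ be a prime power which is neither a prime nor a square. Then there is a family of linear codes over $\F_q$ which asymptotically exceeds the Gilbert--Varshamov bound and can be constructed and encoded in deterministic time $O(N\log^5N)$.
\end{corollary}

We make no claim about fast decoding or about prime fields, and the implied constants are far too large for practical use.

Several ingredients come from earlier work. The Drinfeld modules underlying our tower are those of \cite{BBGS}, and towers attached to parabolic subgroups of $\GL_n$ were studied by Gekeler \cite{Gekeler}. We need a presentation by Artin--Schreier equations with small poles, so we prove what we use about the tower from the beginning. The triangular shape of the Cartier operator in an Artin--Schreier extension is classical; see Madden \cite{Madden} and Booher and Cais \cite{BC}. Couvreur \cite{Couvreur} has used the Cartier operator in coding theory for a different purpose, the study of subfield subcodes. Our recursive evaluation step follows the pattern of Cantor's additive Fourier transform \cite{Cantor}.

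Section 1 recalls the Cartier operator and outlines the method. In Section 2 we construct the tower and the codes and bound their parameters. Section 3 gives the encoder and completes the proof of Theorem \ref{main}. Section 4 contains examples and the proof of Corollary \ref{GV}.

\section{An overview of the method}

Let $F=\F_q(w)$. We consider finite separable extensions $E/F$ which are unramified away from $w=\infty$ and in which $w=0$ splits completely. Such a field $E$ has constant field $\F_q$. Write $N_E=[E:F]$, let $g_E$ be the genus, and let $s_E$ be the sum of the degrees of the places above $\infty$. Put
\[ \chi_E=(2g_E-2+s_E)/N_E. \]
If $A$ is the integral closure of $\F_q[w]$ in $E$, then $A\,dw$ is the module of differentials which are regular away from $\infty$.

For a place $x$ above $\infty$, let $e_x$ be its ramification index over $F$. We measure the poles of a function $f$ and of a differential $\omega$ by
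\[ \delta(f)=\max_{x\mid\infty}\frac{-\ord_x f}{e_x},\qquad
\delta(\omega)=\max_{x\mid\infty}\frac{-\ord_x\omega-1}{e_x}. \]

The Cartier operator $C$ is an additive map on the differentials of $E$. It commutes with separable extension of $E$, satisfies $C(f^p\omega)=fC(\omega)$, and is given in a uniformizer $z$ at any place by
\begin{equation}\label{cartier}
C\Bigl(\sum_i c_iz^i\,\frac{dz}z\Bigr)=\sum_i c_{pi}^{1/p}z^i\,\frac{dz}z;
\end{equation}
see Serre \cite[\S 10]{Serre}. In particular, $C$ preserves $A\,dw$.

\begin{lemma}\label{poles}
The following statements hold.
\begin{enumerate}
\item[\textup{(a)}] We have $\delta(f\omega)\leq\delta(f)+\delta(\omega)$ and $\delta(C\omega)\leq\delta(\omega)/p$.
\item[\textup{(b)}] Neither $\delta(f)$ nor $\delta(\omega)$ increases when $E$ is enlarged.
\item[\textup{(c)}] If $0\neq\omega\in A\,dw$, then the divisor of zeros of $\omega$ away from $\infty$ has degree at most $(\chi_E+\delta(\omega))N_E$.
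\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the definitions and (\ref{cartier}). Part (b) holds because the different exponent at a place of relative ramification index $e$ is at least $e-1$. For (c), the divisor of $\omega$ has degree $2g_E-2$, and its part above $\infty$ has degree at least $-s_E-\delta(\omega)N_E$. \qed
\end{proof}

Now suppose that $E$ lies at the top of a tower with $O(\log N)$ steps of degree $p$, where $N=N_E$. A linear combination of monomials in the generators of the tower can be expanded at all $N$ places above $w=0$ in quasi-linear time. However, such monomials may have $\delta$ as large as a power of $\log N$, so Lemma \ref{poles}(c) gives no bound on the minimum distance.

We remedy this by applying $C^e$, where $p^e$ is a little larger than that power of $\log N$. This divides $\delta$ by $p^e$. By (\ref{cartier}), the only cost is that the expansions must be computed to $p^e$ times the precision.

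It remains to control the dimension of the resulting space of differentials. For this we work relative to a field low in the tower, above which the tower is almost unramified. If every step is an Artin--Schreier extension, then $C^e$ is block triangular in the monomial basis, and each diagonal block is the Cartier operator of that small field. This determines the dimension, and it also allows us to interpolate by recursive back substitution.

\section{The tower and its codes}

\subsection{Setup}

Write $\{j,k\}=\{(n-1)/2,(n+1)/2\}$. The integers $j,k$ are coprime, so we may label them so that $p\nmid k$. Put
\[ \beta=1+\frac1{p^j-1}+\frac1{p^k-1}=1+\frac2\lambda. \]
Then $\beta\leq7/3$, and $\beta\equiv-1\pmod p$ is a $p$-adic unit.

Let $T$ be an indeterminate, let $t=1+T$, and let $\Lambda_m=\F_p[T]/(T^m)$. For a series or truncated series $y=\sum y_iT^i$ we write $y^{(e)}=\sum y_i^{p^e}T^i$, and we use the same notation entrywise for matrices. Let $V_m$ be the set of solutions $y\in F^\sep[T]/(T^m)$ of
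\begin{equation}\label{drinfeld}
y^{(n)}=w\,y^{(j)}+t\,y.
\end{equation}
In coefficients, this equation reads $y_i^q-wy_i^{p^j}-y_i=y_{i-1}$, with $y_{-1}=0$. So $V_m$ is a $\Lambda_m$-module of order $q^m$ whose $T$-torsion has order $q$. It is therefore free of rank $n$, and $V_m/TV_m=V_1$.

The action of $\Gal(F^\sep/F)$ on $V_m$ is unramified away from $\infty$. Reducing (\ref{drinfeld}) modulo $w$, we see that every Frobenius element above $w=0$ acts as multiplication by $t$.

\subsection{Ramification at infinity}

Embed $F^\sep$ in an algebraic closure of $\Fbar_p((1/w))$. Let $I$ be the absolute Galois group of the latter field, with its upper ramification filtration $(I^u)$.

\begin{proposition}\label{local}
There are free direct summands $V_m'\subset V_m$ of rank $j$, compatible with reduction modulo powers of $T$, such that the image of $I^u$ in $\GL(V_m)$ is
\[ \calN_m=1+\Hom_{\Lambda_m}(V_m/V_m',V_m') \]
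for $0<u\leq\beta$ and is trivial for $u>\beta$. The wild inertia group also has image $\calN_m$.
\end{proposition}

\begin{proof}
Let $L$ be the perfect closure of the maximal tame extension of $\Fbar_p((1/w))$. Its absolute Galois group is the wild inertia group, and it contains a compatible system of rational powers of $w$. Let $\deg$ be the negative of the valuation, normalized by $\deg w=1$. For a truncated series in $T$, let $\deg$ be the largest degree of a coefficient. Put
\[ \pi_0=w^{-1/(p^j-1)},\qquad \pi_1=w^{1/(q-p^j)}, \]
so that $w\pi_0^{p^j}=\pi_0$, $\pi_1^q=w\pi_1^{p^j}$, and $\pi_1/\pi_0=w^{\beta/p^j}$. Choose a unit $\xi\in\Fbar_p[[T]]$ with $\xi^{(j)}=-t\xi$ by solving for its coefficients in turn, and write $\theta=\xi^{-1}=\sum\theta_iT^i$.

For $\eta\in\F_{p^k}[T]/(T^m)$, the substitution $y=\pi_1\eta+\pi_0\xi z$ turns (\ref{drinfeld}) into
\begin{equation}\label{perturbed}
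z^{(j)}-z=w^{\beta/p^j}\eta\theta-\gamma z^{(n)},\qquad \gamma=\pi_0^{q-1}\xi^{(n)}\theta/t.
\end{equation}
We first drop the last term and let $z_0$ be any solution of
\begin{equation}\label{model}
z_0^{(j)}-z_0=w^{\beta/p^j}\eta\theta.
\end{equation}
Then $\deg z_0\leq\beta/p^{2j}$, and so
\[ \deg\bigl(\gamma z_0^{(n)}\bigr)\leq\frac{q\beta}{p^{2j}}-\frac{q-1}{p^j-1}<0, \]
because $\beta\leq 7/3<7/2\leq(1-1/q)\,p^{2j}/(p^j-1)$. Hence the contraction $z_1\mapsto z_1^{(j)}+\gamma(z_0+z_1)^{(n)}$ has a unique fixed point $z_1$ of negative degree, and $z=z_0+z_1$ solves (\ref{perturbed}).

Since $\deg(\pi_0\xi z)<\deg\pi_1$, the resulting solution $y$ determines $\eta$. It then determines $z_0$, as two solutions of (\ref{model}) differ by an element of $\F_{p^j}[T]/(T^m)$. There are $p^{km}p^{jm}=q^m$ pairs $(\eta,z_0)$, so we have identified $V_m$ with the set of these pairs. By the uniqueness of $z_1$, this identification is $\Lambda_m$-linear, commutes with wild inertia, and is compatible with truncation.

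Let $V_m'$ be defined by $\eta=0$. It is free of rank $j$, with free quotient. Wild inertia acts trivially on $V_m'$ and on $V_m/V_m'$, so it acts through $\calN_m$, a group of order $p^{jkm}$.

The splitting field over $L$ of $Z^{p^j}-Z=c$ corresponds, under Artin--Schreier theory, to the classes of the elements of $\F_{p^j}c$. The products of elements of $\F_{p^j}$ and $\F_{p^k}$ span $\F_{p^{jk}}$. Therefore, by (\ref{model}), the extension $L(V_m)/L$ corresponds to the classes of $\alpha w^{\beta/p^j}$, where $\alpha$ ranges over the $\F_{p^{jk}}$-span $\Theta$ of $\theta_0,\dots,\theta_{m-1}$. Such a class is also that of $\alpha^{p^j}w^\beta$. Since $\beta$ is a $p$-adic unit, for $\alpha\neq0$ this class is nontrivial and has upper break exactly $\beta$.

It remains to show that $\#\Theta=p^{jkm}$. The map $\phi(\alpha)=(-1)^k\alpha^{p^{jk}}$ on $\Fbar_p$ is $\F_{p^{jk}}$-linear, and applied to coefficients it sends $\theta$ to $t^{-k}\theta$. Thus $(\phi-1)\theta_0=0$, and for $i\geq1$ the element $(\phi-1)\theta_i$ equals $-k\theta_{i-1}$ plus an $\F_p$-combination of $\theta_0,\dots,\theta_{i-2}$. So $(\phi-1)^i$ kills $\theta_0,\dots,\theta_{i-1}$ and sends $\theta_i$ to $(-k)^i\theta_0\neq0$. Hence the $\theta_i$ are linearly independent over $\F_{p^{jk}}$. \qed
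\end{proof}

\subsection{The fields and their genera}

Let $F_1=F(V_1)$. Choose an $\F_p$-basis $a=(a_1,\dots,a_n)$ of $V_1$ whose first $j$ members span $V_1'$, and let $W_1$ be the span of the last $k$ members. By a \emph{lift} of a subspace of $V_1$ we mean a direct summand of $V_m$ which reduces to it modulo $T$. Choose compatible lifts $W_m\subset V_m$ of $W_1$, and let $F_m$ be the fixed field of the stabilizer of $W_m$ in $\Gal(F^\sep/F_1)$.

\begin{proposition}\label{genus}
The extension $F_m/F$ is unramified away from $\infty$, the place $w=0$ splits completely in it, and $[F_m:F_1]=p^{jk(m-1)}$. Every field $F\subset E\subset F_m$ satisfies $\chi_E\leq2/\lambda$, and $\chi_{F_m}\to2/\lambda$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Multiplication by $t$ fixes $V_1$ pointwise and preserves every submodule of $V_m$. With Section 2.1, this gives the first two assertions.

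The lifts of $W_1$ are complements of $V_m'$. They are permuted simply transitively by the elements of $\calN_m$ which are trivial modulo $T$, and there are $p^{jk(m-1)}$ such elements. By Proposition \ref{local} these elements come from $\Gal(F^\sep/F_1)$, which gives the degree. It also follows that the $F$-embeddings of $F_m$ in $F^\sep$ correspond to the pairs $(\sigma a,W)$, where $\sigma\in\Gal(F_1/F)$ and $W$ is an arbitrary lift of $\sigma W_1$.

Let $o_E$ be the number of orbits of $\calN_m$ on the $F$-embeddings of $E$. By Proposition \ref{local}, the permutation representation on these embeddings has Swan conductor $\beta(N_E-o_E)$ at $\infty$. The Grothendieck--Ogg--Shafarevich formula \cite[2.3.1]{Katz} says that the Euler characteristic of a local system on the affine line is its rank minus its Swan conductor at $\infty$. Here it gives $2-2g_E-s_E=N_E-\beta(N_E-o_E)$, that is,
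\[ \chi_E=2/\lambda-\beta\,o_E/N_E. \]

To finish, we show that $o_E/N_E\to0$ for $E=F_m$. Fix $v\in V_m'$ and a linear form $f:V_m\to\Lambda_m$ vanishing on $V_m'$, both nonzero modulo $T$. Put $s=\lfloor m/3\rfloor$. Call a lift $W$ \emph{special} if $f(W)\subset T^{s+1}\Lambda_m$ or $v\in W+T^{s+1}V_m$.

For fixed $\sigma$, write $V_m=W^0\oplus W^1$, where $W^0$ is one lift of $\sigma W_1$. The lifts are then the graphs of the maps $\psi:W^0\to TW^1$. We choose $\psi$ uniformly at random. The first condition can hold only if $f$ vanishes on $W^0$ modulo $T$. In that case $f$ is nonzero on $W^1$ modulo $T$, so the value of $f\circ\psi$ on a basis vector is uniform in $T\Lambda_m$, and the condition has probability at most $p^{-s}$. Writing $v=v^0+v^1$, the second condition says that $\psi(v^0)\equiv v^1\pmod{T^{s+1}}$. It can hold only if $v^1\in TW^1$. In that case $v^0$ is nonzero modulo $T$, so $\psi(v^0)$ is uniform in $TW^1$, and again the probability is at most $p^{-s}$.

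Suppose that $W$ is not special. For $c\in\Lambda_m$, the element $y\mapsto y+cf(y)v$ of $\calN_m$ preserves $W$ only if $cT^sv\in W$, which forces $c\in T^{m-2s}\Lambda_m$. So the orbit of $W$ has at least $p^{m-2s}\geq p^s$ elements. Now $o_E/N_E$ is the average over all embeddings of the reciprocal of the orbit size, so $o_E/N_E\leq3p^{-s}$. \qed
\end{proof}

\subsection{Equations}

We next refine the fields $F_m$ to a tower with steps of degree $p$. Put $E_0=F_1$ and $A_0=\F_q[w,a_1,\dots,a_n]$. The ring $A_0$ is a connected component of a finite \'etale $\F_q[w]$-algebra, so it is the integral closure of $\F_q[w]$ in $E_0$.

For $y\in V_m$, equation (\ref{drinfeld}) says that the column $\mathbf y=(y,y^{(1)},\dots,y^{(n-1)})^{\mathsf T}$ satisfies $\mathbf y^{(1)}=(G+Te_{n1})\mathbf y$. Here $G$ is a companion matrix over $\F_q[w]$ of determinant $\pm1$, and $e_{n1}$ is a matrix unit. Let $Y=(a_i^{p^e})$ be the Moore matrix, with rows indexed by $0\leq e<n$. It is nonsingular and satisfies $Y^{(1)}=GY$. Hence $(\det Y)^{p-1}=\pm1$, and $Y\in\GL_n(A_0)$. The column $z(y)=Y^{-1}\mathbf y$ then satisfies
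\begin{equation}\label{gauge}
z^{(1)}=(1+TB)z,\qquad B=(Y^{(1)})^{-1}e_{n1}Y=\begin{pmatrix}B_{11}&B_{12}\\B_{21}&B_{22}\end{pmatrix},
\end{equation}
where $B$ has entries in $A_0$ and diagonal blocks of sizes $j$ and $k$. Modulo $T$, the column $z(y)$ is the coordinate vector of $y_0$ in the basis $a$.

Apply $z$ to a basis of $W_m$ lifting $a_{j+1},\dots,a_n$. We obtain an $n\times k$ matrix with an upper block $Z_1\equiv0$ and a lower block $Z_2\equiv1$ modulo $T$. The $j\times k$ matrix $X=Z_1Z_2^{-1}$ does not depend on the basis. It determines $W_m$, because $z$ carries a basis of $V_m$ to a basis of $(F^\sep[T]/(T^m))^n$. Its formation commutes with $\Gal(F^\sep/F_1)$ and with truncation. Letting $m$ vary, we obtain a series $X=\sum_{s\geq1}X_sT^s$ such that $F_m$ is generated over $F_1$ by the entries of $X_1,\dots,X_{m-1}$. From (\ref{gauge}) we find
\begin{equation}\label{riccati}
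X^{(1)}-X=T\bigl(B_{12}+B_{11}X-X^{(1)}B_{22}-X^{(1)}B_{21}X\bigr).
\end{equation}

List the entries of $X_1$, then those of $X_2$, and so on, as $x_1,x_2,\dots$. Put $E_i=E_0(x_1,\dots,x_i)$ and $A_i=A_0[x_1,\dots,x_i]$, so that $E_{jk(m-1)}=F_m$. We abbreviate $N_{E_i},g_{E_i},s_{E_i},\chi_{E_i}$ to $N_i,g_i,s_i,\chi_i$. Let $S_i$ be the set of the $N_i$ places of $E_i$ above $w=0$. Finally, fix an integer $h\geq1$ which bounds $\delta$ on the entries of $B$.

\begin{lemma}\label{tower}
For every $i\geq1$ we have $x_i^p-x_i\in A_{i-1}$ and $[E_i:E_{i-1}]=p$. The ring $A_i$ is the integral closure of $\F_q[w]$ in $E_i$, and $\delta(x_i)\leq hi$.
\end{lemma}

\begin{proof}
The coefficient of $T^s$ on the right of (\ref{riccati}) involves only $B$ and the matrices $X_1,\dots,X_{s-1}$. So each step is given by an Artin--Schreier equation, and each has degree exactly $p$ by the degree formula in Proposition \ref{genus}. It follows that $A_i$ is finite \'etale over $A_{i-1}$, hence integrally closed.

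Suppose that the entries of $X_{s'}$ have $\delta\leq hs'$ for all $s'<s$. By (\ref{riccati}), the entries of $X_s^{(1)}-X_s$ have $\delta\leq phs$, so those of $X_s$ have $\delta\leq hs$. Since $x_i$ is an entry of some $X_s$ with $s\leq i$, the last assertion follows by induction. \qed
\end{proof}

\subsection{Differentials on a base field}

Fix an index $b$ and an integer $\kappa$ with
\begin{equation}\label{kappa}
1\leq\kappa\leq N_b-g_b.
\end{equation}
On the curve with function field $E_b$, let $D$ be the divisor of poles of $w$ and let $Z$ be its support, taken with multiplicity one. For an integer $c\geq0$, put
\[ M_c=\{\omega\in A_b\,dw:\delta(\omega)\leq c\}=H^0\bigl(\Omega(Z+cD)\bigr). \]
This line bundle has degree greater than $2g_b-2$. It is thus nonspecial, and
\begin{equation}\label{dimM}
\dim M_c=g_b-1+s_b+cN_b.
\end{equation}
The direct image of $\Omega(Z)$ on $\PP^1$ is a sum of line bundles. So there are an $\F_q[w]$-basis $(\omega_l)$ of $A_b\,dw$ and integers $d_l$ such that each $M_c$ has the basis $\{w^e\omega_l: e\geq0,\ e+d_l\leq c\}$.

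\begin{lemma}\label{onto}
There is an integer $c\geq\max(1,\max_l d_l)$ with $C(M_{pc})=M_c$. For any such $c$, we have $C^e(M_{p^ec})=M_c$ for all $e\geq1$.
\end{lemma}

\begin{proof}
By (\ref{cartier}), the Cartier operator is a surjection of coherent sheaves from the Frobenius direct image of $\Omega(Z)$ to $\Omega(Z)$. Twist by $cD$. As $D$ is ample, the kernel has vanishing $H^1$ for large $c$, and then $C(M_{pc})=M_c$.

For $c'\geq c$, the space $M_{c'}$ is spanned by the spaces $w^iM_c$ with $0\leq i\leq c'-c$. Since $w^iC(\omega)=C(w^{pi}\omega)$, we have $C(M_{pc'})=M_{c'}$ as well. Now iterate. \qed
\end{proof}

Fix such an integer $c$ and put $M=M_c$. At each place of $S_i$, an element of $A_i\,dw$ has an expansion in $\F_q[[w]]\,dw$. From now on we omit $dw$ from these expansions.

\begin{lemma}\label{base}
There are integers $\mu_Q\geq0$ for $Q\in S_b$ and a set $\Sigma\subset S_b$ of size $\kappa$ with the following property. Put $\nu_Q=\mu_Q+1$ for $Q\in\Sigma$, and $\nu_Q=\mu_Q$ otherwise. Then the expansion map
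\[ M\longrightarrow\prod_{Q\in S_b}\F_q[w]/(w^{\nu_Q}) \]
is bijective.
\end{lemma}

\begin{proof}
Consider the line bundle $\mathcal L=\Omega(Z+cD-\sum\mu_QQ)$, starting with all $\mu_Q=0$. At the start $\mathcal L$ is nonspecial and $h^0(\mathcal L)\geq N_b\geq\kappa$.

Suppose that $\mathcal L$ is nonspecial with $h^0(\mathcal L)=l>\kappa$, so that $\deg\mathcal L=l+g_b-1$. If every point of $S_b$ were a base point, then we would have $l\leq\deg\mathcal L-N_b+1$, that is, $N_b\leq g_b$, contrary to (\ref{kappa}). So we can increase some $\mu_Q$ by one in such a way that $h^0$ drops by one, and the new bundle is again nonspecial.

Continue until $h^0(\mathcal L)=\kappa$. Then $\sum\mu_Q=\dim M-\kappa$ and $\deg\mathcal L=\kappa+g_b-1<N_b$. A section of $\mathcal L$ is therefore determined by its values on $S_b$, and hence by its values on a suitable subset $\Sigma$ of size $\kappa$. The map in the statement is now injective, and its source and target have equal dimensions. \qed
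\end{proof}

\subsection{The codes}

Let $r\geq b$, and let $P=p^e$ be a power of $q$. Then $\calC=C^e$ is $\F_q$-linear, and by (\ref{cartier}) it acts on expansions by
\begin{equation}\label{select}
\sum_i c_iw^i\longmapsto\sum_i c_{P(i+1)-1}w^i.
\end{equation}
By Lemma \ref{onto}, we can choose a linear map $\rho:M\to M_{Pc}$ such that $\calC\circ\rho$ is the identity.

For $b\leq i\leq r$, let $U_i$ be the space of formal sums $u=\sum_{\mathfrak m}\mathfrak m\,u_{\mathfrak m}$, where $u_{\mathfrak m}\in M$ and $\mathfrak m$ runs over the monomials in $x_{b+1},\dots,x_i$ of degree less than $p$ in each variable. Define
\[ \Phi_i:U_i\to A_i\,dw,\qquad \Phi_i(u)=\calC\Bigl(\sum_{\mathfrak m}\mathfrak m\,\rho(u_{\mathfrak m})\Bigr). \]
For $Q\in S_i$, let $\mu_Q$ and $\nu_Q$ be the integers attached to the place of $S_b$ below $Q$. Put
\[ J_i=\prod_{Q\in S_i}\F_q[w]/(w^{\nu_Q}), \]
and let $\Psi_i:U_i\to J_i$ be $\Phi_i$ followed by expansion.

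At the $p$ places above a given place of $S_{i-1}$, the expansions of $x_i$ differ from one another by nonzero constants. So by Lagrange interpolation,
\begin{equation}\label{lagrange}
J_i=\bigoplus_{l=0}^{p-1}x_i^l\,J_{i-1}.
\end{equation}

\begin{proposition}\label{triangular}
For $b<i\leq r$, $u\in U_{i-1}$ and $0\leq l<p$, we have
\[ \Psi_i(x_i^lu)\equiv x_i^l\,\Psi_{i-1}(u)\pmod{\textstyle\bigoplus_{l'<l}x_i^{l'}J_{i-1}}. \]
Consequently every $\Psi_i$ is bijective.
\end{proposition}

\begin{proof}
Let $f=x_i^p-x_i$. Then $x_i=x_i^P-f'$, where $f'=f+f^p+\dots+f^{P/p}\in A_{i-1}$. For $\omega\in A_{i-1}\,dw$, the binomial theorem gives
\[ \calC(x_i^l\omega)=\sum_{l'=0}^{l}\binom{l}{l'}x_i^{l'}\,\calC\bigl((-f')^{l-l'}\omega\bigr). \]
The operator $\calC$ preserves $A_{i-1}\,dw$, and the term with $l'=l$ is $x_i^l\calC(\omega)$. This proves the congruence. The map $\Psi_b$ is the bijection of Lemma \ref{base}, so the last assertion follows by induction from (\ref{lagrange}). \qed
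\end{proof}

We can now define the code. Its coordinates are indexed by $S_r$, so its length is $N=N_r=N_0p^r$. A message is a family $(m_Q)$ of elements of $\F_q$, indexed by the $K=\kappa p^{r-b}$ places $Q\in S_r$ above $\Sigma$. Let $\tau\in J_r$ have component $m_Qw^{\mu_Q}$ at these places and $0$ at all others, and put
\begin{equation}\label{encode}
\omega=\Phi_r\bigl(\Psi_r^{-1}(\tau)\bigr).
\end{equation}
Then $\omega$ vanishes to order at least $\mu_Q$ at every $Q\in S_r$. The $Q$-coordinate of the codeword is defined to be the coefficient of $w^{\mu_Q}$ in the expansion of $\omega$ at $Q$. This encoding is linear and systematic.

\begin{proposition}\label{distance}
This code has rate $K/N=\kappa/N_b$, and its minimum distance satisfies
\[ \frac dN\geq1-\frac KN-\frac2\lambda+\frac{\chi_b}2-\frac{phr^2}P. \]
\end{proposition}

\begin{proof}
By Lemma \ref{tower}, every monomial $\mathfrak m$ has $\delta(\mathfrak m)\leq phr^2$. By Lemma \ref{poles}(a) and (b), the differential (\ref{encode}) therefore satisfies
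\[ \delta(\omega)\leq\frac{phr^2+Pc}{P}=c+\frac{phr^2}{P}. \]
Suppose that the message is nonzero, so that $\omega\neq0$, and let $N'$ be the number of zero coordinates of the codeword. Lemma \ref{poles}(c) gives
\[ N'+\sum_{Q\in S_r}\mu_Q\leq\Bigl(\chi_r+c+\frac{phr^2}P\Bigr)N. \]
On the other hand, Lemma \ref{base} and (\ref{dimM}) give
\[ \sum_{Q\in S_r}\mu_Q=p^{r-b}\,(g_b-1+s_b+cN_b-\kappa)\geq\Bigl(\frac{\chi_b}2+c\Bigr)N-K. \]
Subtract, and use the bound $\chi_r\leq2/\lambda$ of Proposition \ref{genus}. \qed
\end{proof}

\section{Algorithmic methods}

We now choose the parameters and carry out (\ref{encode}), which will prove Theorem \ref{main}. The field $E_0$, its basis $a$, the matrix $B$ and the set $S_0$ depend only on $q$, so they are constants of the algorithm. The input is $r$ together with the message.

Throughout this section, $\widetilde O$ suppresses a factor $(\log\log N)^{O(1)}$. Note that $r=O(\log N)$. We use the theorem of Cantor and Kaltofen \cite{CK} that polynomials of degree less than $l$ over any ring can be multiplied in $O(l\log l\log\log l)$ ring operations.

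\medskip\noindent\textbf{Step 1} (\textsf{Choose the base field}): For $m=1,2,\dots$ in turn, put $b=jk(m-1)$ and $\kappa=\lceil RN_b\rceil$. If (\ref{kappa}) holds, compute the following data for $E_b=F_m$:
\begin{itemize}
\item the $\omega_l$ and $d_l$, with each $\omega_l/dw$ written as a polynomial in $w$, the $a_i$ and $x_1,\dots,x_b$;
\item the coordinates of $C(w^i\omega_l)$ in the basis $(\omega_l)$, for $0\leq i<p$;
\item an integer $c$ as in Lemma \ref{onto}, found by trial;
\item the $\mu_Q$, the set $\Sigma$, and the inverse of the bijection in Lemma \ref{base}.
\end{itemize}
For each $m$ this is a finite computation, by linear algebra and any algorithm for Riemann--Roch spaces, such as that of Hess \cite{Hess}. Require all integers in the output, including $m$ and $N_b$, to be written in unary. Stop after $\lfloor\log\log N\rfloor$ elementary steps in total, and keep the last $m$ which was completed.

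Since $g_b\leq1+N_b/\lambda$ and $R<1-1/\lambda$, condition (\ref{kappa}) holds for all large $m$. So this step succeeds for all large $r$, with $b\leq r$, and $m\to\infty$ as $r\to\infty$. By construction, the size of the data and the numbers $m$, $N_b$, $c$ and $\nu=1+\max_Q\mu_Q$ are all $\widetilde O(1)$.

Let $P$ be the least power of $q$ with $P\geq phr^2m$. Then $P=\widetilde O(r^2)$. All series below are computed modulo $w^{P\nu}$, so one product costs $\widetilde O(r^2)$ operations.

\medskip\noindent\textbf{Step 2} (\textsf{Expand the generators}): Expand $a_1,\dots,a_n$ and the entries of $B$ at the places of $S_0$, by Newton iteration. Then for $i=1,\dots,r$ and each place of $S_{i-1}$, compute the expansion of $f=x_i^p-x_i$ from (\ref{riccati}). This takes $O(r)$ products.

Let $f_0$ be the constant term of $f$. Since $w=0$ splits completely, the polynomial $Z^p-Z-f_0$ has $p$ roots $\alpha\in\F_q$. The series
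\[ \alpha-\sum_{l\geq0}(f-f_0)^{p^l} \]
are the expansions of $x_i$ at the $p$ places above the given one. As $\sum_{i\leq r}N_i\leq2N$, the whole step costs $\widetilde O(Nr^3)$ operations.

\medskip\noindent\textbf{Step 3} (\textsf{Compute the lift $\rho$}): The values $C(w^i\omega_l)$ from Step 1 determine $C$ on $A_b\,dw$, through the rule $C(f^p\omega)=fC(\omega)$. Use them to write down the matrix of $\calC:M_{Pc}\to M$, and find a right inverse $\rho$ by Gaussian elimination. Expand the images under $\rho$ of a basis of $M$ at all places of $S_b$. This costs $r^{O(1)}$ operations.

\medskip\noindent\textbf{Step 4} (\textsf{Evaluate}): This step is a subroutine for Steps 5 and 6. Given $u\in U_i$, we expand $\sum\mathfrak m\,\rho(u_{\mathfrak m})$ at every place of $S_i$.

If $i=b$, take linear combinations of the expansions from Step 3. Otherwise, write $u=\sum_{l<p}x_i^lu_l$ with $u_l\in U_{i-1}$, treat the $u_l$ recursively, and combine the results at each place of $S_i$ by Horner's rule. Each level of this recursion costs $\widetilde O(N_ir^2)$ operations in total, and there are at most $r+1$ levels.

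Finally, select coefficients as in (\ref{select}). We obtain the expansions of $\Phi_i(u)$ modulo $w^\nu$, and in particular $\Psi_i(u)$, in $\widetilde O(N_ir^3)$ operations.

\medskip\noindent\textbf{Step 5} (\textsf{Interpolate}): Given $\tau\in J_i$, we compute $\Psi_i^{-1}(\tau)$. If $i=b$, apply the inverse matrix from Step 1. Otherwise put $u=0$, and for $l=p-1,p-2,\dots,0$ do the following. Compute $\tau-\Psi_i(u)$ by Step 4, and extract its coefficient $\tau_l\in J_{i-1}$ of $x_i^l$ in the decomposition (\ref{lagrange}). Then compute $u_l=\Psi_{i-1}^{-1}(\tau_l)$ recursively, and replace $u$ by $u+x_i^lu_l$.

By Proposition \ref{triangular}, after round $l$ the difference $\tau-\Psi_i(u)$ has degree less than $l$ in $x_i$. So $\Psi_i(u)=\tau$ at the end. The cost $\Gamma_i$ satisfies $\Gamma_b=\widetilde O(1)$ and
\[ \Gamma_i\leq p\,\Gamma_{i-1}+\widetilde O(N_ir^3). \]
Since $N_i=pN_{i-1}$, it follows that $\Gamma_r=\widetilde O(Nr^4)$.

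\medskip\noindent\textbf{Step 6} (\textsf{Output the codeword}): Form $\tau\in J_r$ from the message as in Section 2.6, and compute $u=\Psi_r^{-1}(\tau)$ by Step 5. Expand $\Phi_r(u)$ by Step 4, and return the coefficient of $w^{\mu_Q}$ at each $Q\in S_r$.

\medskip
In all we have used $\widetilde O(Nr^4)$ operations. As $r\to\infty$ we have $m\to\infty$, and therefore
\[ \frac KN=\frac{\lceil RN_b\rceil}{N_b}\to R,\qquad \chi_b\to\frac2\lambda,\qquad \frac{phr^2}{P}\leq\frac1m\to0, \]
where the second limit comes from Proposition \ref{genus}. Proposition \ref{distance} now gives $\liminf d/N\geq1-R-1/\lambda$. This proves Theorem \ref{main}. \qed

\begin{remark}
Steps 1, 2 and 3 are independent of the message. The other steps use only additions and multiplications by constants computed in those three steps. So the algorithm also constructs a linear circuit of quasi-linear size for the encoding map.
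\end{remark}

\begin{remark}
We never assume that the curves are ordinary, and $C$ need not be surjective on differentials with few poles. This is why we first allow poles of order $c$ in Lemma \ref{onto} and then impose zeros in Lemma \ref{base}. The value of $c$ cancels in the proof of Proposition \ref{distance}, so the same construction serves for all rates.
\end{remark}

\section{Examples}

We first write out the tower in the smallest case, $q=8$. Here $j=2$, $k=1$, $\beta=7/3$ and $\lambda=3/2$. The field $E_0$ is the splitting field of $y^8+wy^4+y$ over $\F_8(w)$. At the chosen place above $\infty$, the roots $a_1,a_2$ have degree $-1/3$ and the root $a_3$ has degree $1/4$. We have $\det Y=1$, and $B$ is the matrix of rank one with entries $b_ia_l$, where
\[ b_1=a_2^2a_3^4+a_2^4a_3^2,\qquad b_2=a_1^2a_3^4+a_1^4a_3^2,\qquad b_3=a_1^2a_2^4+a_1^4a_2^2. \]
The coefficient of $T$ in (\ref{riccati}) gives the first two steps,
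\[ x_1^2+x_1=b_1a_3,\qquad x_2^2+x_2=b_2a_3. \]
Both right-hand sides have degree $7/12=\beta/p^j$, in agreement with the proof of Proposition \ref{local}. The coefficient of $T^2$ gives the next two steps,
\[ x_{i+2}^2+x_{i+2}=b_i(a_1x_1+a_2x_2)+b_3a_3x_i^2\qquad(i=1,2). \]
Theorem \ref{main} yields codes over $\F_8$ whose rate and relative distance sum to at least $1/3$ in the limit.

Next we compare with the Gilbert--Varshamov bound at relative distance $1/2$. There that bound gives the rate
\[ R_{\mathrm{GV}}=\frac12-\log_q\Bigl(2\sqrt{1-1/q}\Bigr), \]
while Theorem \ref{main} gives the rate $1/2-1/\lambda$. Table 1 lists both for four fields.

\begin{table}[h]
\[
\setlength\arraycolsep{0.8em}
\begin{array}{c|c|c||cc}
q & (j,k) & 1/\lambda & 1/2-1/\lambda & R_{\mathrm{GV}} \\
\hline
128 & (4,3) & 11/105 & 0.395 & 0.358 \\
243 & (3,2) & 17/208 & 0.418 & 0.374 \\
343 & (1,2) & 3/32 & 0.406 & 0.382 \\
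1331 & (1,2) & 13/240 & 0.446 & 0.404
\end{array}
\]
\centering\textbf{Table 1}: Asymptotic rates at relative distance $1/2$
\end{table}

For every other $q=p^n>125$ with $n\geq3$ odd, the integer $x=p^{(n-1)/2}$ is at least $13$, and $q\leq x^3$. Therefore
\[ \frac1\lambda<\frac1{x-1}<\frac{0.68}{3\ln x}<\log_q\Bigl(2\sqrt{1-1/q}\Bigr). \]
So $1/2-1/\lambda>R_{\mathrm{GV}}$ in every case, and Corollary \ref{GV} follows.

\end{document}
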